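\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.94in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\bV}{\mathbb V}
\newcommand{\bB}{\mathbb B}
\newcommand{\bG}{\mathbf G}
\newcommand{\gd}{\mathfrak g^{\mathrm{der}}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Spa}{\operatorname{Spa}}
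\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\oS}{\overline S}
\title{THE PERFECTOID LOCUS OF A SHIMURA VARIETY\texorpdfstring{\\}{ }AT ARBITRARY LEVEL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every Shimura datum, every prime $p$ and every compact subgroup
$H\subset\bG(\Q_p)$, we determine exactly where the Shimura variety of
level $K^pH$ and its toroidal compactifications are perfectoid. A point has
a perfectoid neighborhood if and only if the Lie algebra of $H$ meets the
nilradical of its Hodge--Tate parabolic trivially. The whole variety is
perfectoid if and only if this Lie algebra meets the closure of one
Richardson orbit only in zero. Sufficiency follows from a criterion
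involving a single layer of the tower. Necessity follows from a theorem of
the fixed part on $p$-adic discs. No integral model is used.
\end{abstract}

\section{Introduction}

Shimura varieties with full level structure at $p$ are perfectoid in the
Hodge type case by Scholze \cite{Sch15}, and in the abelian and pre-abelian
cases by Shen \cite{Shen} and Hansen--Johansson \cite{HJ}. Toroidal
compactifications of Hodge type are treated in \cite{PS,Lan}. For general
data, He \cite{He} proved a pointwise statement. Partofard \cite{Par} then
proved perfectoidness for proper Shimura varieties with a limpid integral
model, and Nath \cite{Nath} proved it for all minimal compactifications
when $p$ is sufficiently large.

Full level is one member of a family of limits, indexed by the compact
subgroups $H\subset\bG(\Q_p)$. For other members, the known results
concern particular groups and particular open subsets. They include the
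anticanonical towers of \cite{Sch15,CGH}, and the parabolic levels of
modular curves and Harris--Taylor varieties studied by Ludwig \cite{Lud}
and Johansson--Ludwig \cite{JL}. Hansen's appendix to \cite{JL} shows that
other parabolic quotients of the Lubin--Tate tower are not perfectoid. We
give a necessary and sufficient condition, valid for all data, primes and
levels.

Let $(\bG,\mathbf X)$ be a Shimura datum of dimension $d$ and let $p$ be
any prime. Let $E/\Q_p$ be a finite extension containing the reflex field,
and let $C/E$ be complete and algebraically closed. Fix a neat $K^p$, a
compact subgroup $H\subset\bG(\Q_p)$, and a compact open $K_0\supset H$.
Choose a smooth projective toroidal compactification $\oS$ of
$S=\Sh_{K^pK_0}$ with strict normal crossings boundary, and let $\oS_{K'}$
be its normalization in $\Sh_{K^pK'}$. Put
\[
 \oS_H=\varprojlim_{H\subset K'\subset K_0}(\oS_{K',C}^{\mathrm{an}})^\diamond,
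\]
where $K'$ runs over open subgroups, and let $S_H\subset\oS_H$ be the
preimage of $S$. For $H=1$ write $S_\infty\subset\oS_\infty$.

Let $K$ be the quotient of $K_0$ that acts faithfully on the tower. The
kernel is central, and is trivial for data of Hodge type. Thus
$\fk=\operatorname{Lie}K$ contains the Lie algebra $\gd$ of
$\bG^{\mathrm{der}}_{\Q_p}$. Let $\fh\subset\fk$ be the Lie algebra of the
image of $H$. The Hodge--Tate period map $\pi_\HT:\oS_\infty\to\Fl$ takes
values in a variety of parabolic subgroups. Let $\fn_y$ be the Lie algebra
of the unipotent radical of the parabolic $y$, and put
\[
 \Fl_H=\{y\in\Fl:\ \fn_y\cap(\fh\otimes k(y))=0\},\qquad
 \mathcal N=\bigcup_{y\in\Fl(C)}\fn_y\subset\gd_C .
\]
The set $\Fl_H$ is Zariski open and $H$-stable. The cone $\mathcal N$ is
the closure of a Richardson orbit and has dimension $2d$.

\begin{theorem}\label{thm:main}
For every $(\bG,\mathbf X)$, $p$ and $H$ as above:
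\begin{enumerate}
\item The largest open subdiamond of $\oS_H$ represented by a perfectoid
space is $\pi_\HT^{-1}(\Fl_H)/H$.
\item $S_H$ is perfectoid $\iff$ $\oS_H$ is perfectoid $\iff$
$\fh_C\cap\mathcal N=0$.
\end{enumerate}
\end{theorem}

The main theorem of \cite{Par} is the case where $H=1$ and $S$ has a smooth
proper limpid model. Here are some further cases.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item If $H$ lies in a torus, then $\oS_H$ is perfectoid.
\item If $S_H$ is perfectoid, then $\fh\cap\gd$ has codimension at least
$2d$ in $\gd$.
\item For the Siegel datum, let $L_0$ be a $\Q_p$-rational Lagrangian.
Suppose $\fh$ lies between the parabolic subalgebra stabilizing $L_0$ and
its nilradical, as for $\Gamma_0(p^\infty)$. The perfectoid locus is
exactly where the Hodge--Tate Lagrangian is transverse to $L_0$.
\item For a unitary datum of signature $(1,n-1)$ with
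$\bG^{\mathrm{der}}_{\Q_p}=\mathrm{SL}_n$, the level
$\mathrm{SO}_n(\Z_p)$ is perfectoid. For even $n$, the level
$\mathrm{Sp}_n(\Z_p)$ is not.
\end{enumerate}
\end{corollary}

As in \cite{Par}, ``perfectoid'' means that the diamond is representable.
We make no assertion about minimal compactifications.

\subsection{Proof Strategy}

\medskip\noindent
\textbf{A Criterion at Finite Level.}
Suppose that the first layer of a tower contains the $p$-th roots of good
coordinates, and that the structure group acts on the fiber nearly by
translations. We show that the tower is affinoid perfectoid. The first
layer bounds the torsion in the cohomology of a lattice of functions on
the fiber, and Frobenius improves the bound to almost vanishing. The
lattice is defined by decay of Mahler coefficients, like the
super-H\"older functions of Berger--Rozensztajn \cite{BR}.

\medskip\noindent
\textbf{Kummer Coordinates from the Sen Map.}
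Deep layers of a $p$-adic Lie tower are abelian, a fact exploited by Sen
\cite{Sen}. Where the geometric Sen map is injective modulo $\fh$, their
Kummer generators provide the required coordinates. This works for any
torsor. For $H=1$ it gives the diamond form of one implication in a
conjecture of Rodr\'iguez Camargo \cite[Conjecture 3.3.5]{RCa}, which
Bellovin--Cai--Howe \cite{BCH} proved for abelian varieties.

\medskip\noindent
\textbf{Rigid Discs at the Remaining Points.}
The converse is false for general torsors, by Qiu--Yu \cite{QY}. For
Shimura varieties we integrate a nonzero vector of $\fn_y\cap\fh_C$ to a
nonconstant rigid disc in $S_H$, which a perfectoid space cannot contain.
The tool is a theorem of the fixed part. Its proof is in the spirit of
Berger's differential equation \cite{Ber} and of Shimizu's study of de Rham
local systems near classical points \cite{Shi}.

\medskip\noindent
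\textbf{Surjectivity of the Period Map.}
A Chern class computation shows that $\pi_\HT$ is surjective on
$\oS_\infty$. The theorem of the fixed part moves a boundary point into
the interior without changing its period. This turns the local criterion
into the global one.

\section{Review of Sen Theory and the Period Map}

Normalize $v(p)=1$. Fix compatible $p$-power roots of unity, and use them
to trivialize Tate twists. Fix $\varpi\in C^\flat$ with $\varpi^\sharp=p$
and with compatible rational powers, and put $p^a=(\varpi^a)^\sharp$. The
letter $C'$ denotes a complete algebraically closed extension of $C$. We
assume $d\geq1$, since for $d=0$ the diamond $S_H$ is a profinite set.

\subsection{Charts and the Geometric Sen Map}

A \emph{chart} is a pair $(X,f)$, where $X$ is an affinoid over $C$ and
$f:X\to\mathbb A^d$ is \'etale. We give $X$ the log structure of the
divisor $f_1\cdots f_d=0$, and write $X^\circ$ for its complement. Covers
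are finite Kummer \'etale and their fiber products are normalized. Torsors
and cohomology are pro-Kummer-\'etale \cite{DLLZa}. A reader interested
only in proper Shimura varieties may take the $f_i$ to be units in
Sections~\ref{sec:depth}--\ref{sec:transverse}.

The covers $X[f^{1/p^l}]$, with the coordinates $f^{1/p^l}$, are charts.
Their limit $X_\infty$ is a torsor under $\Gamma=\Z_p^d$, with basis
$\gamma_i$. By Abhyankar's lemma \cite[\S4.2]{DLLZa}, a Galois cover whose
group has exponent dividing $l$ becomes \'etale over $X[f^{1/l}]$. If $Y$
is a limit of covers, the sections $\cO(Y)$ of the completed structure
sheaf are the functions on the diamond $Y$. Indeed, both are the invariant
functions on a perfectoid Galois cover.

\begin{theorem}[{\cite[Theorems 3.3.2 and 3.3.4]{RCa}}]\label{thm:sen}
A torsor $\wt X\to X$ under a compact $p$-adic Lie group $K$ has a
geometric Sen map
\[
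 \theta:T_X(-\log)\otimes\cO_{\wt X}\longrightarrow\fk\otimes\cO_{\wt X},
\]
compatible with pullback and with homomorphisms of groups. For
$K\subset\mathrm{GL}_N(\Z_p)$ it is computed as follows. Suppose
$Q\in\mathrm{GL}_N(\cO(\wt X\times_XX_\infty))$ satisfies $g^*Q=g^{-1}Q$
for $g\in K$, and $\gamma_i^*Q=QP_i$ with $P_i\in\mathrm{GL}_N(\cO(X))$
close to $1$. Then $\theta(f_i\partial_{f_i})=Q(\log P_i)Q^{-1}$. Such a
$Q$ exists locally after extracting roots of $f$.
\end{theorem}

The formula shows that $\theta$ commutes with extension of $C$, and that
the Kummer $\Z_p$-torsor of a unit $\eta$ has Sen map $d\log\eta$. It also
shows that, at a point where $f_i=0$, the value of
$\theta(f_i\partial_{f_i})$ is the logarithm of the generator of inertia
along $f_i=0$. In particular this value lies in $\fk$.

We use the following form of the Tate--Sen method; compare \cite[\S3]{BC}.

\begin{lemma}[Decompletion]\label{lem:TS}
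Let a Banach ring $\wt R=R\oplus R'$ be the orthogonal sum of a subring and
an $R$-submodule. Let $\gamma$ be an isometric automorphism preserving
both, such that $\gamma-1$ has an inverse of norm at most $c_0$ on $R'$.
\begin{enumerate}
\item If $P\in M_N(\wt R)$ and $\delta=\|P-1\|<c_0^{-1}$, there is $Q$ with
$\|Q-1\|\leq c_0\delta$ such that $Q^{-1}P\gamma(Q)$ lies in $M_N(R)$ and
is within $\delta$ of $1$.
\item If $P\in M_N(R)$ and $\|P-1\|<c_0^{-1}$, every $F\in\wt R^N$ with
$P\gamma(F)=F$ lies in $R^N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P'$ be the $R'$-component of $P$ and solve $(\gamma-1)Z=-P'$. Then
$(1+Z)^{-1}P\gamma(1+Z)$ differs from $P-P'$ by at most
$c_0\delta\|P'\|$. Iteration proves (1). In (2), the $R'$-component $F'$
satisfies $(\gamma-1)F'=(1-P)\gamma(F')$, which forces $F'=0$.
\end{proof}

\begin{lemma}[Kummer generators approximate the Sen map]\label{lem:congruence}
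Let $\lambda:M_N(\Q_p)\to\Q_p$ be linear. There is a constant $c$,
depending only on $p$ and $\lambda$, with the following property. Let
$n\geq\max(c,k)$, and consider a torsor under
$K\subset1+p^nM_N(\Z_p)$ on $\mathbb T=\Spa C'\langle U^{\pm1}\rangle$.
Suppose that $g\mapsto p^{-n}\lambda(g-1)$ defines a homomorphism
$K\to\Z/p^k$, whose torsor is $\mathbb T[\eta^{1/p^k}]$ for a unit $\eta$.
Then
\[
 U\partial_U\log\eta\equiv p^{-n}\lambda(\theta(U\partial_U))\pmod{p^{k-c}}.
\]
\end{lemma}
\begin{proof}
Take the product with the Kummer $\Z_p$-torsor of $\eta$, represented by
$a\mapsto\left(\begin{smallmatrix}1&p^na\\0&1\end{smallmatrix}\right)$, and
subtract the new upper right entry from $\lambda$. The product torsor
reduces to the subgroup on which $\lambda(g-1)\equiv0\bmod p^{n+k}$. So we
may assume this congruence on $K$, and must prove
$\lambda(\theta(U\partial_U))\equiv0\bmod p^{n+k-c}$.

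The local system is trivial modulo $p^n$. Almost purity therefore gives
$Q\equiv1\bmod p^{n-1}$ with $g^*Q=g^{-1}Q$. Apply Lemma~\ref{lem:TS} to
$\cO(\mathbb T_\infty)=\widehat\bigoplus C'U^\alpha$ with $c_0=|p|^{-1}$.
We may then assume that $P=Q^{-1}\gamma^*Q$ has entries in
$\cO(\mathbb T)$ and that $P\equiv Q\equiv1\bmod p^{n-2}$. Modulo
$p^{2n-5}$,
\[
 \theta(U\partial_U)\equiv P-1\equiv\gamma^*Q-Q,\qquad g^*Q-Q\equiv1-g .
\]
Thus $\lambda(Q)$ is $K$-invariant modulo $p^{n+k-c}$. After increasing
$c$, almost purity makes it congruent to some $z\in\cO(\mathbb T_\infty)$.
Then $\lambda(P-1)\equiv(\gamma-1)z$. The projection onto $\cO(\mathbb T)$
has norm one, fixes the left side and kills the right side.
\end{proof}

\subsection{The Hodge--Tate Period Map}\label{ss:period}

The tower $\oS_\infty\to\oS_C$ is a $K$-torsor with unipotent inertia. The
monodromy group of a connected component has Lie algebra contained in
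$\gd$. This holds because an arithmetic subgroup of $\bG(\Q)$ is
commensurable with the product of its derived and central parts, and the
central part acts trivially.

A representation $V$ of $\bG^{\mathrm{ad}}_{\Q_p}$ gives a local system
$\bV$ on $\oS_E$. We use three facts.

\smallskip\noindent
(A) By \cite[Theorems 3.2.12 and 5.3.1]{DLLZb}, there is a tensor functor
$V\mapsto\cV$ to filtered log connections on $\oS_E$ with nilpotent
residues, and there are filtered horizontal tensor isomorphisms
\begin{equation}\label{eq:dR}
 \bV\otimes\cO\bB_{\dR,\log}\simeq\cV\otimes\cO\bB_{\dR,\log}.
\end{equation}
Over $\mathbb C$, the bundle $\cV$ is the canonical extension of the
automorphic bundle. In particular, for $V=\gd$ the Hodge filtration has
degrees $-1,0,1$, and the Kodaira--Spencer map
$T_{\oS}(-\log)\to\operatorname{gr}^{-1}\cV$ is an isomorphism.

\smallskip\noindent
(B) Put $\mathbb M_0=(\cV\otimes\cO\bB^+_{\dR,\log})^{\nabla=0}$. The
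equivariant map $\pi_\HT$ records the position of this lattice relative to
$\bV\otimes\bB_\dR^+$; see \cite[\S\S2.2 and 4]{RCb}. For $V=\gd$, the
image of $t\mathbb M_0$ in $\gd\otimes\cO$ is $\pi_\HT^*\fn$.

\smallskip\noindent
(C) By \cite[Theorem 1.1.4 and \S5]{RCb}, the Sen map of $\oS_\infty$ is an
isomorphism from $T_{\oS}(-\log)\otimes\cO$ onto
$\pi_\HT^*\fn\subset\gd\otimes\cO$.

\section{Charts of Small Depth}\label{sec:depth}

For rational $\rho>0$, let $B_\rho\subset\mathbb G_m^d$ be the polydisc
$v(u_i-1)\geq\rho$. Put $\eps=1/(8d)$.

\begin{definition}
Let $f:X\to\mathbb A^d$ be \'etale over $\mathbb G_m^d$, and put
$X^\circ=f^{-1}(\mathbb G_m^d)$. We say that $(X,f)$ has \emph{depth at
most $\rho$} if the following holds for all $C'$ and all
$x\in X^\circ(C')$: the map $u\mapsto f(x)u$ lifts to a map
$B_{\rho,C'}\to X_{C'}$ sending $1$ to $x$. We call this lift the
\emph{ball} at $x$.
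\end{definition}

A $\mu_{p^k}$-torsor on a ball is obtained by extracting a $p^k$-th root of
a unit $\eta$ with $\eta(1)=1$, since a Tate algebra is factorial. Such a
unit satisfies $\|\eta-1\|<1$. An \emph{eigenfunction} on a
$\mu_{p^k}$-torsor is a function $s$ with $\zeta^*s=\zeta s$ for all
$\zeta\in\mu_{p^k}$. All norms of functions are supremum norms.

\begin{lemma}[Depth and normalized traces]\label{lem:depth}
\begin{enumerate}
\item Every chart has finite depth. An abelian cover of exponent $p^k$,
with the same $f$, increases depth by at most $k+2$.
\item If $(X,f)$ has depth at most $\rho$, then $(X[f^{1/p^l}],f^{1/p^l})$
has depth at most $\eps$ for $l\geq\rho+c$, where $c$ depends only on $p$
and $d$.
\item Let $(X,f)$ be a chart of depth at most $\eps$, and let $X'\to X$ be
a $\mu_{p^k}$-torsor, $k\geq0$. Every $\Gamma$-eigencomponent of an
eigenfunction $s$ on $X'\times_XX[f^{1/p^l}]$ has norm at most
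$|p|^{-1/8}\|s\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The derivations $f_i\partial_{f_i}$ are bounded on $\cO(X)$. For large
$\rho$, the series $\exp(\sum\log(u_i)f_i\partial_{f_i})$ therefore defines
a map $B_\rho\times X\to X$ lifting multiplication. A unit $\eta$ on
$B_\rho$ with $\eta(1)=1$ is congruent to $1$ modulo $p^{k+2}$ on
$B_{\rho+k+2}$, and so is a $p^k$-th power there.

(2) This follows from $v(u^p-1)\geq\min\{pv(u-1),1+v(u-1)\}$.

(3) Norms can be computed over $X^\circ$, hence over the balls $B_\eps$.
The pullback of $X[f^{1/p^l}]$ to such a ball is
$B_\eps[u^{1/p^l}]=B_{\eps/p^l}$. There $s=\eta^{1/p^k}g$, where $|\eta|=1$
and $g\in\cO(B_{\eps/p^l})$. Put $z_i=(u_i^{1/p^l}-1)/p^{\eps/p^l}$. Modulo
the maximal ideal, $z_i^{p^l}\equiv(u_i-1)/p^\eps$. Hence the monomials
$z^j$ with all $j_i<p^l$ form a basis of $\cO^+(B_{\eps/p^l})$ over
$\cO^+(B_\eps)$. Each $p^{d\eps}z^j$ is an integral linear combination of
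the eigenvectors $u^\alpha$, and $d\eps=1/8$.
\end{proof}

We cannot shrink charts freely, because shrinking increases depth. So we
need the following statement for arbitrary \'etale $f$.

\begin{lemma}[The Kummer tower of a chart]\label{lem:tower}
For every chart, $X_\infty$ is affinoid perfectoid and
$\bigcup_l\cO(X[f^{1/p^l}])$ is dense in $\cO(X_\infty)$. Moreover
$R\Gamma(X_\infty,\cO^+/p)$ is almost isomorphic to $\cO^+(X_\infty)/p$.
\end{lemma}
\begin{proof}
Let $\Spa A$ be a polydisc about $0$ containing $f(X)$. By
\cite[Proposition 1.7.1]{Hub}, we have
$\cO(X)=A\langle x_1,\dots,x_N\rangle/(g_1,\dots,g_N)$ for polynomials
$g_i$ with invertible Jacobian. By Newton's method, a sufficiently small
perturbation of the $g_i$ does not change this $A$-algebra. Replace $g_i$
by $g_i+p^ax_i^b$, with $b$ larger than all the degrees and $a\gg0$. Then
$A[x]/(g)$ is finite over $A$, and $X$ is the rational subset $|x_i|\leq1$
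of its adic spectrum. A finite algebra over an affinoid perfectoid has an
affinoid perfectoid diamond \cite[Theorem 10.11]{BS}. Applying this over
the perfectoid polydisc, we see that $X_\infty$ is a rational subset of an
affinoid perfectoid.

Cover $X$ by finitely many rational subsets $U$ on which $f$ is a composite
of rational embeddings and finite \'etale maps. For these $U$ and their
intersections the lemma is standard (\cite[\S4]{Sch13},
\cite[\S\S5.4, 6.1]{DLLZa}); the roots of order prime to $p$ used in the
second reference contribute no cohomology. The last assertion then follows
from almost acyclicity of $\cO^+$ on $X_\infty$.

For large $l$, Lemma~\ref{lem:depth} bounds by $|p|^{-1/8}$ the normalized
trace $R_l:\cO(U_\infty)\to\cO(U[f^{1/p^l}])$. Hence $R_l(s)\to s$ for
every $s$. These traces agree on intersections, so they glue and prove
density.
\end{proof}

\begin{lemma}[Large eigenfunctions]\label{lem:eigen}
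Let $(W,T)$ be a chart of depth at most $\eps$, let $W^\chi\to W$ be a
$\mu_{p^k}$-torsor, and let $w\in W$ have rank one. There are an
eigenfunction $s$ on $W^\chi$ and $\alpha\in(\Z[1/p]\cap[0,1))^d$ such that
$s/T^\alpha$ is a function on $W^\chi\times_WW_\infty$ of norm at most $1$,
with absolute value greater than $|p|$ above $w$.
\end{lemma}
\begin{proof}
The torsor is finite \'etale over $W_\infty$. Almost purity gives functions
$a_i,b_i$ of norm at most $1$ on it such that $\sum_ia_i\,\zeta^*b_i$ equals
$p^{1/2}$ for $\zeta=1$ and $0$ otherwise. The eigenfunctions
$s_i=\sum_\zeta\zeta^{-1}\zeta^*b_i$ satisfy $\sum a_is_i=p^{1/2}$. At a
chosen point above $w$, one of them has absolute value at least
$|p|^{1/2}$. By density we may assume that it is defined at a finite level.
One of its $\Gamma$-eigencomponents $s'$ satisfies the same lower bound,
and $\|s'\|\leq|p|^{-1/8}$ by Lemma~\ref{lem:depth}(3). Take
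$s=p^{1/8}s'T^\alpha$, with $\alpha$ chosen to make $s$ invariant under
$\Gamma$.
\end{proof}

\section{A Criterion for Perfectoidness at Finite Level}

\begin{lemma}[Recognizing affinoid perfectoids]\label{lem:recognize}
Let $Y=\varprojlim Y_i^\diamond$ be a limit of affinoids over $C$.
\begin{enumerate}
\item If $\cO(Y)$ is a perfectoid algebra, then $Y$ is affinoid perfectoid.
\item This holds if the $Y_i$ are covers of a chart and $H^1(Y,\cO^+/p)$ is
almost zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $Z=\Spa(\cO(Y),\cO^+(Y))$. There is a tautological map
$\alpha:Y\to Z$. The maps $\cO(Y_i)\to\cO(Y)$ give $\beta:Z\to Y$ with
$\beta\alpha=\mathrm{id}$. Since $\alpha^*$ is bijective on functions,
$\beta^*$ is its inverse. Thus $\alpha\beta$ is the identity on $\cO(Z)$,
and so on $Z$.

(2) Frobenius is an isomorphism of sheaves $\cO^+/p^{1/p}\to\cO^+/p$, so
both have almost zero $H^1$. By successive approximation,
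$\cO^+(Y)/p^a\to H^0(Y,\cO^+/p^a)$ is an almost isomorphism for $a=1/p$ and
$a=1$. Hence Frobenius $\cO^+(Y)/p^{1/p}\to\cO^+(Y)/p$ is an almost
isomorphism. By \cite[Lemma 5.6]{Sch12}, $\cO(Y)$ is perfectoid.
\end{proof}

\begin{proposition}[One Kummer layer suffices]\label{prop:criterion}
Let $(W,f)$ be a chart of depth at most $\eps$, and let $\wt W\to W$ be a
torsor under a pro-$p$ group $\Pi$. Let $\Pi$ act continuously on
$\Z_p^m$, $m\geq d$, by maps
\[
 g(x)=x+a(g)+p^e\phi_g(x),
\]
where $a(g)\in\Z_p^m$, each $\phi_g:\Z_p^m\to\Z_p^m$ is $1$-Lipschitz, and
$p^e\geq4mp$. Suppose that the $(\Z/p)^d$-torsor induced by
$(a_1,\dots,a_d)\bmod p$ is $W[f^{1/p}]$. Then $Y=\wt W\times^\Pi\Z_p^m$ is
affinoid perfectoid.
\end{proposition}
\begin{proof}
\emph{Step 1: a filtration.}
The functions $b_\nu(x)=\prod_i\binom{x_i}{\nu_i}\bmod p$, for
$\nu\in\mathbb N^m$, form a basis of $C(\Z_p^m,\mathbb F_p)$. Define the
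weight
\[
 |\nu|=\nu_1+\dots+\nu_d+2(\nu_{d+1}+\dots+\nu_m),
\]
and let $F_j$ be the span of the $b_\nu$ with $|\nu|\leq j$. Then
$F_iF_j\subset F_{i+j}$. The functions of $x\bmod p^l$ are spanned by the
$b_\nu$ with all $\nu_i<p^l$, so they lie in $F_{2mp^l}$. We claim that
\begin{equation}\label{eq:mahler}
 b_\nu\circ g\equiv b_\nu+\sum_{i\leq d}a_i(g)\,b_{\nu-1_i}\pmod{F_{|\nu|-2}},
\end{equation}
where $1_i$ is the $i$-th basis vector and terms with a negative index are
zero.

By Vandermonde's identity, $b_\nu(g(x))$ is the sum of the terms
$b_{\nu-\lambda-\mu}(x)\,b_\lambda(a(g))\,b_\mu(p^e\phi_g(x))$. The terms
with $\mu=0$ give the right side of \eqref{eq:mahler}. For $\mu\neq0$,
choose $l$ with $p^l\leq\max\mu_i<p^{l+1}$. If $l<e$, the last factor
vanishes. Otherwise it depends only on $x\bmod p^{l+1-e}$, and the term has
weight at most
\[
 |\nu|-p^l+2mp^{l+1-e}\leq|\nu|-p^l/2\leq|\nu|-2 .
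\]
This proves the claim.

Let $\mathcal C$ be the sheaf on $W$ associated with
$C(\Z_p^m,\mathbb F_p)$. By \eqref{eq:mahler}, for rational $h>0$ the
elements $\varpi^{h|\nu|}b_\nu$ span a $\Pi$-stable lattice. It defines a
subsheaf $\mathcal C_h\subset\mathcal C\otimes\cO^{\flat+}$. Let $\tau_i$
be the operator that lowers $\nu_i$ by one on this scaled basis. For
$h=1/2$, pullback by $g$ acts modulo $\varpi$ as
$1+\varpi^{1/2}\sum_{i\leq d}a_i(g)\tau_i$. Hence $\mathcal C_{1/2}/\varpi$
is the sheaf associated with the $\Gamma$-module
\[
 L=\bigoplus_{\nu\in\mathbb N^m}\cO_C/p,\qquad\gamma_i=1-p^{1/2}\tau_i .
\]

\emph{Step 2: $\varpi^{3/4}$ kills $H^j(W,\mathcal C_{1/2}/\varpi)$ for
$j>0$.}
By Lemma~\ref{lem:tower}, this group is almost
$H^j(\Gamma,\cO^+(W_\infty)\otimes L)$. Let $P_\psi$ be the
$\psi$-eigenspace of $\cO^+(W_\infty)$, for $\psi$ a character of $\Gamma$
of finite order. By Lemma~\ref{lem:depth}(3) and density, multiplication by
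$p^{1/8}$ on this cohomology almost factors through
$\bigoplus_\psi H^j(\Gamma,P_\psi\otimes L)$. It suffices to show that
$p^{1/2}$ kills each summand.

The summand is the cohomology of the Koszul complex of the operators
\[
 (\psi_i-1)-\psi_ip^{1/2}\tau_i,\qquad\psi_i=\psi(\gamma_i).
\]
Suppose $v(\psi_i-1)\leq1/2$ for some $i$. Since $\tau_i$ is locally
nilpotent, the $i$-th operator is $\psi_i-1$ times an automorphism of the
complex. Thus $\psi_i-1$ kills all the cohomology.

Otherwise each operator is a unit times $p^{1/2}(\tau_i+c_i)$, with $c_i$
nilpotent in $\cO_C/p$. The operator $\tau_i$ is split surjective, hence so
is $\tau_i+c_i$. These operators act on separate tensor factors of $L$. The
two-term complex of each is the sum of a module in degree zero and a
complex on which $p^{1/2}$ is null-homotopic. The same is then true of
their tensor product, also after tensoring with $P_\psi$.

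\emph{Step 3: Frobenius.}
Let $\mathcal M$ be the derived $\varpi$-completion of
$R\Gamma(W,\mathcal C_{1/2})$, and let $j>0$. Step 2 gives
$\varpi^{3/4}H^j(\mathcal M)\subset\varpi H^j(\mathcal M)$. The module
$\varpi^{3/4}H^j(\mathcal M)$ is therefore $\varpi$-divisible. It is also
derived complete, so it vanishes. Consequently $\varpi^{3/2}$ kills
$H^j(W,\mathcal C_{1/2}/\varpi^s)$ for every $s$.

The $l$-th power of Frobenius on $\cO^{\flat+}$ identifies
$\mathcal C_{1/(2p^l)}/\varpi$ with $\mathcal C_{1/2}/\varpi^{p^l}$. So
$\varpi^{3/(2p^l)}$ kills $H^j(W,\mathcal C_{1/(2p^l)}/\varpi)$. The
increasing union of the $\mathcal C_{1/(2p^l)}$ is almost equal to
$\mathcal C\otimes\cO^{\flat+}$, and cohomology commutes with filtered
colimits. Hence
\[
 H^j(Y,\cO^+/p)=H^j(W,\mathcal C\otimes\cO^{\flat+}/\varpi)
\]
is almost zero. Apply Lemma~\ref{lem:recognize}.
\end{proof}

\section{Perfectoidness at Transverse Points}\label{sec:transverse}

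Let $Y$ be a limit of covers of a chart. Call a rank-one point $y\in|Y|$
\emph{good} if its closure lies in an affinoid perfectoid open of $Y$.

Consider the rational subsets of $Y$ that come from a finite level and
contain $\overline{\{y\}}$. Their intersection is $\overline{\{y\}}$,
because distinct rank-one points are separated by strict inequalities. By
constructible compactness, every open containing $\overline{\{y\}}$
contains one of them.

\begin{lemma}[Finite quotients]\label{lem:quotient}
If a finite group $\Delta$ acts on the tower defining $Y$, and $y$ is good,
then the image of $y$ in $Y/\Delta$ is good.
\end{lemma}
\begin{proof}
By the same compactness argument, there is an affinoid perfectoid rational
subset $U\supset\overline{\{y\}}$, coming from a finite level, with
$U\cap\delta U=\varnothing$ whenever $\delta y\neq y$. Intersecting
translates makes it stable under the stabilizer $\Delta_y$. Then
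$U/\Delta_y$ is open in $Y/\Delta$, contains the closure of the image of
$y$, and is a limit of affinoids. Its ring of functions
$\cO(U)^{\Delta_y}$ is perfectoid, since invariants of a perfectoid algebra
under a finite group are perfectoid \cite[\S3.3]{KL}. Apply
Lemma~\ref{lem:recognize}(1).
\end{proof}

\begin{theorem}[Transverse points are perfectoid]\label{thm:transverse}
Let $(X,T)$ be a chart, let $\wt X\to X$ be a torsor under a compact
$p$-adic Lie group $K$, and let $H\subset K$ be closed. Suppose that
$\theta$ is injective modulo $\fh$ at a point $x\in|\wt X|$. Then the image
of $x$ in $\wt X/H$ has an affinoid perfectoid open neighborhood.
\end{theorem}
\begin{proof}
We replace $x$ by its rank-one generization and prove that its image is
good.

\emph{Step 1: normalization.}
Lemma~\ref{lem:quotient} allows the following operation. Replace $K$ by an
open normal subgroup $K'$, and $H$ by $H\cap K'$. Replace $X$ by a rational
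subset of $\wt X/K'$ containing the closure of the image of $x$. Then
extract enough roots of $T$ to obtain a chart again. So we may assume that
$K$ is a pro-$p$ subgroup of $\mathrm{GL}_N(\Z_p)$, that $T_1,\dots,T_r$
vanish at $x$, and that the other $T_i$ are units.

The vectors $\theta(T_i\partial_{T_i})(x)$, $i\leq r$, lie in $\fk$ and are
independent modulo $\fh$. Extend them to a basis $Y_1,Y_2,\dots$ of $\fk$
in which the $Y_i$ with $i>m$ span $\fh$. Let $\ell_j$ be the dual basis.
After reordering $Y_{r+1},\dots,Y_m$, the matrix
\[
 \Theta=\bigl(\ell_j\theta(T_i\partial_{T_i})\bigr)_{i,j\leq d}
\]
is invertible at $x$. Repeat the operation, now with $p$-power roots only.
We may then assume that $\Theta$ is invertible on all of $\wt X$, and that
$K$ normalizes $\Lambda=\bigoplus\Z_pY_i$. Multiply the basis by a power of
$p$ so that $\Lambda\subset M_N(\Z_p)$ and
$[\Lambda,\Lambda]\subset p\Lambda$. For some integer $a$ we have
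\[
 \theta(T_i\partial_{T_i})(x)=p^aY_i\qquad(i\leq r).
\]
From now on, constants depend only on these data.

For $n\geq n_0$, the set $K_n=\exp(p^n\Lambda)$ is an open normal subgroup
of $K$, and $H_n=H\cap K_n$ equals $\exp(p^n(\Lambda\cap\fh))$. In the
coordinates $p^{-n}\log$, the Campbell--Hausdorff formula writes the group
law as $Y+Z+p^n\Psi(Y,Z)$, with $\Psi$ an integral restricted power series.
In particular $K_n/K_{2n}$ is abelian of exponent $p^n$. By Hensel's lemma,
$z\mapsto\exp(p^n\sum_{i\leq m}z_iY_i)H_n$ identifies $\Z_p^m$ with
$K_n/H_n$, and
\begin{equation}\label{eq:action}
 \exp(p^nY)\cdot z=z+(\ell_j(Y))_{j\leq m}+p^n\phi_Y(z)
\end{equation}
with $\phi_Y$ an integral restricted power series.

\emph{Step 2: Kummer generators.}
Take $n=2^jn_0$ with $j$ large, and put $k=n/2$. Apply
Lemma~\ref{lem:depth}(1) to the solvable group $K/K_{n_0}$ and then to each
doubling of the level. It shows that $\wt X/K_n$ has depth at most
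$n+O(\log n)$. The exponent of $K/K_n$ divides $p^{n+O(1)}$. We can
therefore choose $M=n+O(\log n)$ such that
\[
 W=(\wt X/K_n)\times_XX[T^{1/p^M}],\qquad T_W=T^{1/p^M},
\]
is a chart of depth at most $\eps$, and such that $b=M-n+a\geq0$. Note that
$b<k$ for large $n$. Let $\wt W\to W$ be the pulled back $K_n$-torsor.
Choose a point of $\wt W$ above $x$, with image $w\in W$.

For $j\leq d$ define a character $\chi_j:K_n\to\Z/p^k$ by
$\chi_j(\exp(p^nY))=\ell_j(Y)$. Apply Lemma~\ref{lem:eigen} to its torsor,
obtaining $s_j$ and $\alpha_j$. Put
\[
 W'=\{|s_j/T_W^{\alpha_j}|\geq|p|\text{ for all }j\},\qquad
 f_j=s_j^{p^k}\in\cO(W).
\]
A power of $s_j/T_W^{\alpha_j}$ is a function on $W$. So $W'$ is a rational
subset of $W$, and it contains $\overline{\{w\}}$.

For $i\leq r$, the $i$-th inertia generator at our point is
$\exp(p^{n+b}Y_i)$. Inertia fixes $s_j/T_W^{\alpha_j}$, because this
eigenvector does not vanish at the point. Hence
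$p^k\alpha_{j,i}=p^b\delta_{ij}$ for $i\leq r$. On $W'$ we thus have
\begin{equation}\label{eq:shape}
 f_j=T_{W,j}^{p^b}\cdot\text{unit}\quad(j\leq r),\qquad
 f_j=\text{unit}\quad(j>r).
\end{equation}

\emph{Step 3: the $f_j$ give a chart of small depth.}
Let $y\in W'^\circ(C')$ and consider the ball $B_\eps\to W_{C'}$ at $y$.
The function $|T_W^{\alpha_j}|$ is constant on it. So, up to a scalar,
$s_j=\eta_j^{1/p^k}g_j$, where $\eta_j$ is a unit with $\eta_j(1)=1$ and
$|g_j|=|s_j/T_W^{\alpha_j}|$. Thus $\|g_j\|\leq1$ and $|g_j(1)|\geq|p|$. On
$B_4$, both $\eta_j$ and $g_j/g_j(1)$ are congruent to $1$ modulo $p^2$.
It follows that $B_4$ maps into $W'$, and that on $B_4$
\[
 \Phi_j:=\log(f_j/f_j(y))\equiv\log\eta_j\pmod{p^k},\qquad\|\Phi_j\|\leq1 .
\]

Write $u=1+p^4z$ on $B_4$. Apply Lemma~\ref{lem:congruence} to the torus
$U\mapsto z=(U-1)1_i$ and to a fixed linear extension of $\ell_j$ to
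$M_N(\Q_p)$. For $\tilde y\in\wt W$ above $y$, it gives
\[
 \Bigl(\frac{\partial\Phi_j}{\partial z_i}(0)\Bigr)\equiv
 p^{M-n+4}\,\Theta(\tilde y)\pmod{p^{k-O(1)}} .
\]
The matrix $\Theta^{-1}$ is bounded, $M-n=O(\log n)$ and $k=n/2$. For large
$n$ this Jacobian therefore has an inverse of norm at most
$|p|^{-\kappa}$, with $\kappa=O(\log n)$ independent of $y$ and $C'$. By
Hensel's lemma, $\Phi$ has a right inverse fixing the origin on the
polydisc of radius $|p|^{2\kappa+2}$. So $f$ is \'etale on $W'^\circ$, and
$(W',f)$ has depth $O(\log n)$.

By \eqref{eq:shape}, the determinant of
$(\partial\log f_j/\partial\log T_{W,i})$ is a function on $W'$. It is
bounded below on $W'^\circ$, so it is a unit. Again by \eqref{eq:shape},
the normalized cover $W'[f^{1/p^b}]$ is finite \'etale over $W'$, and
$f^{1/p^b}$ is a chart on it with the same boundary. Hence
\[
 W''=W'[f^{1/p^{k-1}}],\qquad f''=f^{1/p^{k-1}},
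\]
is a chart. For large $n$ it has depth at most $\eps$, by
Lemma~\ref{lem:depth}(2).

\emph{Step 4: conclusion.}
Let $\wt W'\subset\wt W$ be the preimage of $W'$. Let $\Pi\subset K_n$ be
the common kernel of the $\chi_j\bmod p^{k-1}$. Then $\wt W'\to W''$ is a
$\Pi$-torsor, and $\Pi/H_n=p^{k-1}\Z_p^d\times\Z_p^{m-d}$. Divide the first
$d$ coordinates by $p^{k-1}$. The action \eqref{eq:action} then has the
form required in Proposition~\ref{prop:criterion}, with $e=n/2$. The first
layer is $W'[f^{1/p^k}]=W''[(f'')^{1/p}]$. For large $n$, it follows that
$\wt W'/H_n$ is affinoid perfectoid. Finally, $\wt X/H$ is the quotient of
$\wt W/H_n$ by the finite group $H/H_n\times\Gamma/p^M$, so
Lemma~\ref{lem:quotient} applies.
\end{proof}

\section{A Theorem of the Fixed Part on a Disc}

Let $D$ be a closed disc about the origin, with coordinate $z$. We allow
its radius to shrink. Let $D_\infty$ be its Kummer tower and $\gamma$ the
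generator of $\Gamma=\Z_p$. Put
\[
 q=[(1,\zeta_p,\zeta_{p^2},\dots)],\qquad t=\log q,\qquad
 u=[z^\flat],\qquad B^+=B_\dR^+(C).
\]
Thus $\gamma(u)=qu$. Let $\bV$ be a Kummer \'etale $\Q_p$-local system on
$D$ that admits a lattice and has unipotent inertia at the origin. We view
it as a $\Gamma$-equivariant local system on $D_\infty$, and put
\[
 \wt M(\bV)=\varprojlim_j\varinjlim_D\ (\bV\otimes\bB_\dR^+/t^j)(D_\infty).
\]

\begin{proposition}[Fixed part]\label{prop:fixed}
Let $V$ be the fiber of $\bV$ at the origin. If $s\in\wt M(\bV)$ is
$\Gamma$-invariant and its value $s(0)\in V\otimes B^+$ lies in $V$, then
$s$ is the germ of a $\Gamma$-invariant section of $\bV$.
\end{proposition}
\begin{proof}
We extend $s$ to the relative Fargues--Fontaine curve. Use the norms
$|\sum p^i[x_i]|_\rho=\max|p|^i|x_i|^\rho$ on Witt vectors. Fix a rational
$a$ with $1/p<a<1$ and put $I=[a,pa]$. Let $\bB_I$ be the corresponding
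period sheaf, and let $B_I$ be its value on $C$.

The element $(q^{p^l}-1)/(q^{p^{l-1}}-1)$ is primitive of degree one and
vanishes only at radius $\rho=p^{-l}$. This has three consequences.
\begin{enumerate}
\item[(i)] $q-1$ generates the kernel of $B_I\to C$, and the completion
along this kernel is $B^+$.
\item[(ii)] For $n\geq1$, the element $(q^n-1)/(q-1)$ is a unit of $B_I$,
and $|q^n-1|_\rho\geq|n|\,|q-1|_\rho$.
\item[(iii)] $q^{1/p}-1$ is a unit of $B_I$. It is divisible in
$A_{\mathrm{inf}}$ by $q^\alpha-1$ for every
$\alpha\in\Z[1/p]\setminus\Z$.
\end{enumerate}
For the unit disc,
$\bB_I(D_\infty)=\widehat\bigoplus_{\alpha\geq0}B_Iu^\alpha$. By (iii),
Lemma~\ref{lem:TS} applies, with $R$ the part with integral exponents and
$c_0=\|(q^{1/p}-1)^{-1}\|$. It applies with the same constant on smaller
discs, modulo $t^j$, and with $I$ replaced by $[a,a]$.

Choose $n_1$ with $\|p^{n_1}/[\varpi]\|<c_0^{-1}$ in $B_I$. Since $\gamma$
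is unipotent on $V$, there is a lattice in $V$ on which it is trivial
modulo $p^{n_1}$. After shrinking and rescaling $D$, this lattice extends
to a lattice $\mathbb L\subset\bV$ with $\mathbb L/p^{n_1}$ constant. The
group $H^1(D_\infty,\mathbb L\otimes\mathbb A_{\mathrm{inf}})$ is killed by
$[\varpi]$ \cite[Lemma 4.12 and Theorem 6.5]{Sch13}. So we may lift
$[\varpi]$ times a constant basis modulo $p^{n_1}$, and divide by
$[\varpi]$. This gives a basis $e$ of $\bV\otimes\bB_I$ on $D_\infty$ with
$\gamma(e)=eP$ and $\|P-1\|<c_0^{-1}$. By Lemma~\ref{lem:TS}(1) we may
assume $P=\sum_{n\geq0}P_nu^n$. The matrix $P_0$ describes $\gamma$ on
$V\otimes B_I$, so it is unipotent.

Write $s=eF$. By Lemma~\ref{lem:TS}(2) modulo each $t^j$, we have
$F=\sum_{n\geq0}F_nu^n$ with $F_n\in(B^+)^N$, where $N=\dim V$. Invariance
says that
\begin{equation}\label{eq:recursion}
 (1-q^nP_0)F_n=\sum_{i<n}q^iP_{n-i}F_i .
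\end{equation}
The hypothesis on $s(0)$ gives $F_0\in B_I^N$. For $n\geq1$,
\[
 (1-q^nP_0)^{-1}=\sum_{i<N}(1-q^n)^{-i-1}q^{ni}(P_0-1)^i .
\]
By induction and (ii), the entries of $F_n$ lie in $B_I[1/(q-1)]$. They
also lie in $B^+$, so by (i) they lie in $B_I$. The same formulas give
\[
 |F_n|_\rho\leq|F_0|_\rho\,|n!|^{-N}|q-1|_\rho^{-nN}\qquad(\rho\in I).
\]
This bound grows exponentially in $n$, uniformly in $\rho$. So $F$
converges on a smaller disc, and $s$ comes from an invariant section $s_I$
of $\bV\otimes\bB_I$.

Both $s_I$ and $\varphi(s_I)$ restrict to invariant sections of
$\bV\otimes\bB_{[a,a]}$. They agree at the origin, since $s(0)\in V$. By
Lemma~\ref{lem:TS}(2) and \eqref{eq:recursion}, an invariant section is
determined by its value at the origin. Hence $\varphi(s_I)=s_I$. The kernel
of $\varphi-1:\bB_I\to\bB_{[a,a]}$ is $\Q_p$
\cite[Proposition II.2.5]{FS}, so $s_I$ is a section of $\bV$.
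\end{proof}

\section{Rigid Discs and the Perfectoid Locus}

We return to the notation of the introduction.

\subsection{Arcs over $B_\dR^+$}

The complete discrete valuation ring $B^+$ contains $E$, and $C/E$ is
separable. So we can fix an $E$-algebra section $\sigma:C\to B^+$. It need
not be continuous. Fix $x\in\oS_\infty(C)$, with image $\bar x\in\oS(C)$,
and put $\tilde x=\sigma(\bar x)\in\oS(B^+)$. Enlarging $E$ if necessary,
choose algebraic \'etale coordinates $T_i$ over $E$ near $\bar x$. We
require that the boundary be $T_1\cdots T_r=0$, and that $T_i(\bar x)=0$
exactly for $i\leq r$.

Braces denote germs of convergent power series. Put
\[
 \cA=\varprojlim_j(B^+/t^j)\{u\}\ \subset\ \wt\cA=\wt M(\Q_p).
\]
An \emph{arc} is an $E$-morphism $\tilde c:\operatorname{Spec}\cA\to\oS$
with $\tilde c(0)=\tilde x$ and $\tilde c^*T_i=u\beta_i$, $\beta_i(0)=1$,
for $i\leq r$. For $i>r$ put $\beta_i=\tilde c^*T_i$. Modulo $t$, an arc is
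the germ of a map of log spaces $c:D\to\oS_C$. Write
$\Fil^0(\tilde c^*\cV[1/t])=\sum_it^{-i}\tilde c^*\Fil^i\cV$.

\begin{lemma}[Comparison along an arc]\label{lem:arc}
There are tensor isomorphisms
\[
 \wt M(c^*\bV)\simeq\Fil^0(\tilde c^*\cV[1/t])\otimes_\cA\wt\cA ,
\]
under which $\gamma$ acts as $\exp(t\nabla_{u\partial_u})\otimes\gamma$ and
$\mathbb M_0$ corresponds to $\tilde c^*\cV\otimes\wt\cA$. If $r=0$, the
resulting isomorphism $V\otimes B^+\simeq\Fil^0(\cV_{\tilde x}[1/t])$ at
the origin does not depend on the arc.
\end{lemma}
\begin{proof}
Let $\mathcal U$ be obtained from an affinoid neighborhood of $\bar x$ by
adjoining full level structure and all $T_i^{1/p^\infty}$. On $\mathcal U$
we have $\cO\bB_{\dR,\log}^+=\bB_\dR^+[[y_1,\dots,y_d]]$ with
$T_i=[T_i^\flat]\exp(y_i)$. Moreover $\Fil^0\cO\bB_{\dR,\log}$ is the
$t$-adic completion of $\bB_\dR^+[y/t]$; see \cite[\S2.3]{DLLZb}.

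Let $D'\to D_\infty$ be the pro-\'etale torsor of level structures and of
$p$-power roots of the units $\beta_i\bmod t$. It maps to $\mathcal U$,
with $T_i^\flat=z^\flat\beta_i^\flat$ for $i\leq r$ and
$T_i^\flat=\beta_i^\flat$ otherwise. Consider the substitution
\[
 y_i\longmapsto\log(\beta_i/[\beta_i^\flat])\in t\bB_\dR^+(D'),
\]
read modulo each power of $t$ on a sufficiently small disc. It defines a
filtered homomorphism from $\cO\bB_{\dR,\log}(\mathcal U)$ to
$\bB_\dR(D')$. It sends $T_i$ to $\tilde c^*T_i$, so by \'etaleness it
restricts to $\tilde c^*$ on functions. Base change of \eqref{eq:dR} gives
the isomorphism over $D'$, with the stated effect on $\mathbb M_0$. The
substitution is equivariant for the group of $D'/D_\infty$, so the
isomorphism descends. For $r=0$, its value at the origin involves only
$\tilde x$.

Conjugating the substitution by $\gamma$ replaces $\tilde c(u)$ by
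$\tilde c(qu)$. Sections of $\bV$ are horizontal, so their images under the
two substitutions are related by Taylor's formula. This gives the operator
$\exp(t\nabla_{u\partial_u})$.
\end{proof}

We next put the connections in normal form. Set $z_i=T_i-T_i(\tilde x)$ and
work over the ring $\varprojlim_j(B^+/t^j)\{z_1,\dots,z_d\}$. Let $R_i$,
$i\leq r$, be the residues at $\tilde x$, and put $R=\sum R_i$. There is a
unique trivialization of $\cV$ by $\cV_{\tilde x}$, equal to the identity
at the origin, in which
\[
 \nabla=d+\sum_{i\leq r}R_i\,d\log z_i .
\]
To construct it, solve degree by degree along the Euler vector field. In
degree $n$ one inverts $n+\operatorname{ad}R$. Since $R$ is nilpotent, the
accumulated denominators are bounded powers of $n!$, and the series
converges near the origin modulo each $t^j$. Integrability then gives the
displayed form. By uniqueness the trivializations respect tensor products.

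Let $\cL$ be $\cV_{\tilde x}$ for $V=\gd$. It is the Lie algebra of the
$B^+$-group of tensor automorphisms of $V\mapsto\cV_{\tilde x}$. In our
trivialization the Hodge filtration is a map $F(z)$ to a flag scheme of
this group. By the Kodaira--Spencer isomorphism,
\begin{equation}\label{eq:KS}
 R_i\cdot F(0)\ \ (i\leq r),\qquad\partial_{z_i}F(0)\ \ (i>r)
\end{equation}
form a basis of its tangent space at $F(0)$. The implicit function theorem
holds for these rings: solve modulo $t$ and lift by Hensel's lemma.

\subsection{Points where transversality fails}

\begin{proposition}[A rigid disc]\label{prop:disc}
Let $x\in S_\infty(C)$ and $y=\pi_\HT(x)$. If $\fn_y\cap\fh_C\neq0$, there
is a map $D\to S_H$ sending the origin to the image of $x$, whose composite
to $S_C$ is nonconstant. In particular, the image of $x$ has no perfectoid
open neighborhood.
\end{proposition}
\begin{proof}
Choose $0\neq\xi\in\fn_y\cap\fh_C$.

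\emph{A rational tensor killed by $\xi$.}
The conjugates of $\xi$ under the abstract group
$\operatorname{Aut}(C/\Q_p)$ are nilpotent elements of $(\fh\cap\gd)_C$.
Their one-parameter unipotent subgroups generate a connected algebraic
subgroup $\mathbf H'$ of the adjoint group, defined over $\Q_p$. Its Lie
algebra is generated by these conjugates, so it lies in $\fh\cap\gd$. By
Chevalley's theorem, $\mathbf H'$ is the stabilizer of a line $\Q_pw$ in a
representation $V$ of $\bG^{\mathrm{ad}}_{\Q_p}$. A group generated by
unipotent subgroups has no nontrivial character. So $\mathbf H'$ is the
stabilizer of the vector $w$, and $\xi w=0$.

\emph{Dividing $\xi$ by $t$.}
Split the Hodge filtration by a cocharacter, so that
$\cL=\cL^{-1}\oplus\cL^0\oplus\cL^1$. The comparison at $\tilde x$ gives
\[
 \gd\otimes B^+=t\cL^{-1}\oplus\cL^0\oplus t^{-1}\cL^1 .
\]
This is a grading of Lie algebras. Hence $t\cL^{-1}$ is the nilradical of a
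parabolic $\tilde y\in\Fl(B^+)$, and $\tilde y$ lifts $y$ by (B). The point
$\sigma(y)$ is another lift. By smoothness of the orbit map,
$\sigma(y)=\exp(tZ)\tilde y$ for some $Z\in\gd\otimes B^+$. The displayed
grading shows that $tZ\in\cL$, so $\exp(tZ)$ preserves $t\cL$. Therefore
\[
 \sigma(\xi)\in\fn_{\sigma(y)}\subset t\cL .
\]
Put $\xi'=\sigma(\xi)/t\in\cL$. Since $\sigma$ is $\Q_p$-linear,
$\xi'w=0$. Since $\xi\neq0$, the component of $\xi'$ in $\cL^{-1}/t$ is
nonzero.

\emph{The disc.}
Here $r=0$, so $F$ is a local isomorphism by \eqref{eq:KS}. Let $\tilde c$
be the arc with $F\circ\tilde c=\exp(u\xi')F(0)$. Its reduction $c$ has
nonzero derivative. We have
\[
 \Fil^0(\tilde c^*\cV[1/t])=\exp(u\xi')\,(V\otimes_{\Q_p}\cA),
\]
and this module contains the horizontal element $w=\exp(u\xi')w$. By
Lemma~\ref{lem:arc} we obtain an invariant element of $\wt M(c^*\bV)$ with
value $w$ at the origin. By Proposition~\ref{prop:fixed}, $w$ extends to a
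section of $c^*\bV$ on a smaller $D$.

Let $\Pi\subset K$ be the monodromy group of $c^*S_\infty$, based at $x$.
It fixes $w$, and its Lie algebra lies in $\gd$ by \S\ref{ss:period}. Hence
$\operatorname{Lie}\Pi\subset\fh$. Shrinking $D$ puts $\Pi$ inside any
given open subgroup of $K$, and so inside the image of $H$. Then $c$ lifts
to the required map $D\to S_H$.

Suppose the image of $x$ lies in an affinoid perfectoid open
$\Spa(A,A^+)$. After shrinking $D$, we get a map $A\to\cO(D)$. The algebra
$A$ is topologically generated by elements having all $p$-power roots. A
nonzero function $\eta$ on $D$ with all $p$-power roots is a unit, and
$d\log\eta=p^l\,d\log\eta^{1/p^l}$ for all $l$. Logarithmic derivatives of
units on $D$ are uniformly bounded, so $\eta$ is constant. Thus $D\to S_H$
is constant, a contradiction.
\end{proof}

\subsection{The boundary and the image of the period map}

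\begin{proposition}[Moving off the boundary]\label{prop:boundary}
Every open neighborhood of a point $x\in\oS_\infty(C)$ contains a point of
$S_\infty(C)$ with the same Hodge--Tate period.
\end{proposition}
\begin{proof}
Assume $r>0$. By \eqref{eq:KS} and the implicit function theorem, the
equation
\[
 \exp\Bigl(\sum_{i\leq r}R_i\log\beta_i\Bigr)
 F(u\beta_1,\dots,u\beta_r,z_{r+1},\dots,z_d)=F(0)
\]
has a solution $\beta_i(u),z_i(u)\in\cA$ with $\beta_i(0)=1$ and
$z_i(0)=0$. It defines an arc $\tilde c$. Change the trivialization of
$\tilde c^*\cV$ by the displayed exponential. The connection becomes
$d+R\,d\log u$ and the filtration becomes constant.

Take $V=\gd$. Let $\wt D\to D_\infty$ be the pulled back $K$-torsor. Choose
a point of $\wt D$ over the origin mapping to $x$, and use it to identify
the fiber of $c^*\bV$ with $V$. Lemma~\ref{lem:arc} gives
$\wt M(c^*\bV)=V\otimes\wt\cA$, with the diagonal action of $\gamma$ and
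with constant lattice $\mathbb M_0=\cL\otimes\wt\cA$. Regard $V$, with its
$\Gamma$-action, as an equivariant constant local system. The map
$v\mapsto v\otimes1$ is then an invariant element of
$\wt M(\operatorname{Hom}(V,c^*\bV))$, equal to the identity at the origin.
By Proposition~\ref{prop:fixed} it is a map of local systems on a smaller
disc.

Let $\wt D^0\subset\wt D$ be the connected component of the chosen point.
On $\wt D^0$ this map agrees with the tautological trivialization of $\bV$.
So $\mathbb M_0$ is constant in that trivialization, and $\pi_\HT$ is
constant on $\wt D^0$ by (B). For small $D$, the image of $\wt D^0$ lies in
any given neighborhood of $x$. Finally $\wt D^0$ surjects onto $D$, and $c$
maps the punctured disc into $S$.
\end{proof}

\begin{proposition}[Surjectivity of the period map]\label{prop:surjective}
Every $y\in\Fl(C)$ is the period of a point of $S_\infty(C')$ for some
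$C'$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:boundary}, applied over $C'$, it suffices to find
a point of $|\oS_\infty|$ above $y$. The line bundle
$\omega=\Omega^d_{\oS}(\log)$ is the pullback of an ample bundle on the
minimal compactification \cite[Proposition 3.4]{Mum}. Hence its top
self-intersection $(\omega^d)$ is positive. Choose a prime $\ell\neq p$
dividing neither $(\omega^d)$ nor the pro-order of $K$.

Suppose that $\pi_\HT$ misses $y$. By (C), the pullback of $\omega$ to
$\oS_\infty$ is $\pi_\HT^*\det\fn^\vee$. The variety $\Fl_C\setminus\{y\}$
is connected, smooth and not proper of dimension $d$, so its $H^{2d}$ with
coefficients in $\mathbb F_\ell$ vanishes. Therefore $c_1(\omega)^d$
vanishes in
\[
 H^{2d}(\oS_\infty,\mathbb F_\ell)=\varinjlim_{K'}H^{2d}(\oS_{K',C},\mathbb F_\ell);
\]
see \cite[Proposition 14.9]{Sch17}. It thus vanishes at some finite level.
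There its degree is $\deg(\oS_{K'}/\oS)\,(\omega^d)$, which is prime to
$\ell$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in|\oS_\infty|$. If $\pi_\HT(x)\in\Fl_H$, then by (C) the Sen map is
injective modulo $\fh$ at $x$. Theorem~\ref{thm:transverse} gives a
perfectoid neighborhood of the image of $x$ in $\oS_H$.

Suppose that $\pi_\HT(x)\notin\Fl_H$ and that the image of $x$ lies in a
perfectoid open. Both conditions persist when we pass to the rank-one
generization and enlarge $C$. So we may assume $x\in\oS_\infty(C)$. By
Proposition~\ref{prop:boundary} we may assume $x\in S_\infty(C)$. This
contradicts Proposition~\ref{prop:disc}, and (1) follows.

If $\fh_C\cap\mathcal N=0$, the Zariski open set $\Fl_H$ contains every
$C$-point, so it is all of $\Fl$. Then $\oS_H$ and its open subset $S_H$
are perfectoid. Otherwise some $y\in\Fl(C)$ lies outside $\Fl_H$. By
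Proposition~\ref{prop:surjective} it is the period of a point of
$S_\infty$, and by (1) the diamond $S_H$ is not perfectoid.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(1) The space $\fh\cap\gd$ lies in the Lie algebra of a maximal torus,
which has no nonzero nilpotent element over $C$.

(2) A linear subspace of codimension less than $2d$ meets the closed
$2d$-dimensional cone $\mathcal N$ nontrivially.

(3) For the Lagrangian $L$ corresponding to $y$ we have
$\fn_y=\operatorname{Sym}^2L$. If $L\cap L_0\neq0$, then
$\operatorname{Sym}^2(L\cap L_0)$ lies in $\fn_y\cap\fh_{k(y)}$. If
$L\cap L_0=0$, the two parabolics are opposite and the intersection is
zero.

(4) Here $\mathcal N$ consists of the nilpotent matrices of rank at most
one. Elements of $\mathfrak{so}_n$ have even rank, while the long root
vectors of $\mathfrak{sp}_n$ have rank one.
\end{proof}

\begin{thebibliography}{DLLZb}\small
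\bibitem[BC]{BC} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[BCH]{BCH} R. Bellovin, H. Cai and S. Howe, \emph{Characterizing perfectoid covers of abelian varieties}, preprint, 2025.
\bibitem[Ber]{Ber} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem[BR]{BR} L. Berger and S. Rozensztajn, \emph{Decompletion of cyclotomic perfectoid fields in positive characteristic}, Ann. H. Lebesgue 5 (2022).
\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).
\bibitem[CGH+]{CGH} A. Caraiani, D. Gulotta, C.-Y. Hsu, C. Johansson, L. Mocz, E. Reinecke and S.-C. Shih, \emph{Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations}, Compos. Math. 156 (2020).
\bibitem[DLLZa]{DLLZa} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic adic spaces: some foundational results}, in $p$-adic Hodge Theory, Singular Varieties, and Non-Abelian Aspects, Springer, 2023.
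\bibitem[DLLZb]{DLLZb} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[He]{He} T. He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, J. Amer. Math. Soc. 39 (2026).
\bibitem[HJ]{HJ} D. Hansen and C. Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, arXiv:2011.03951.
\bibitem[Hub]{Hub} R. Huber, \emph{\'Etale Cohomology of Rigid Analytic Varieties and Adic Spaces}, Vieweg, 1996.
\bibitem[JL]{JL} C. Johansson and J. Ludwig, \emph{A quotient of the Lubin--Tate tower II}, with an appendix by D. Hansen, arXiv:1812.08203.
\bibitem[KL]{KL} K. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory, II: Imperfect period rings}, arXiv:1602.06899.
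\bibitem[Lan]{Lan} K.-W. Lan, \emph{Closed immersions of toroidal compactifications of Shimura varieties}, Math. Res. Lett. 29 (2022).
\bibitem[Lud]{Lud} J. Ludwig, \emph{A quotient of the Lubin--Tate tower}, arXiv:1611.03685.
\bibitem[Mum]{Mum} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[Nat]{Nath} A. Nath, \emph{Canonical subgroups and perfectoid Shimura varieties}, arXiv:2612.42188.
\bibitem[Par]{Par} A. Partofard, \emph{Perfectoidness of proper Shimura varieties with limpid integral models}, arXiv:2609.33808.
\bibitem[PS]{PS} V. Pilloni and B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).
\bibitem[QY]{QY} T. Qiu and J. Yu, \emph{On the surjectivity of the geometric Sen map of perfectoid torsors}, arXiv:2609.08287.
\bibitem[RCa]{RCa} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid spaces}, arXiv:2205.02016.
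\bibitem[RCb]{RCb} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Sch12]{Sch12} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
\bibitem[Sch13]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sch17]{Sch17} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Sen]{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972).
\bibitem[She]{Shen} X. Shen, \emph{Perfectoid Shimura varieties of abelian type}, arXiv:1507.01824.
\bibitem[Shi]{Shi} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. 158 (2022).
\end{thebibliography}

\end{document}
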